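# Deterministic diagonalization in nearly matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that diagonalizes an arbitrary complex $n\times n$ matrix to backward error $\delta$ in $n^{\omega+\varepsilon}\operatorname{polylog}(n/\delta)$ bit operations, for any fixed $\varepsilon>0$. The condition number of the eigenvector matrix and the inverse eigenvalue gap are polynomial in $n/\delta$. This derandomizes pseudospectral shattering and the diagonalization theorem of Banks, Garza-Vargas, Kulkarni and Srivastava, up to the degrees of the polynomials. The best previous deterministic algorithm takes cubic time in exact real arithmetic. The same bit complexity follows for Schur forms, Hermitian eigendecompositions and arbitrary matrix pencils.

## 1. Introduction

Let $\|\cdot\|$ be the operator norm and $\omega<2.372$ the exponent of matrix multiplication. Given $A$ with $\|A\|\le1$, the diagonalization problem asks for a diagonal $D$ and a well-conditioned $V$ with $\|A-VDV^{-1}\|\le\delta$. Since $A$ may be defective, an algorithm must find a nearby matrix whose eigenproblem is well conditioned. Finding one is called *pseudospectral shattering*.

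### Previous results

- Banks, Garza-Vargas, Kulkarni and Srivastava [BGKS] shatter by adding a Gaussian matrix. Their randomized algorithm uses $n^{\omega+\varepsilon}\operatorname{polylog}(n/\delta)$ bit operations and achieves $\|V\|\|V^{-1}\|\le32n^{2.5}/\delta$. They ask for a deterministic construction. The question is Problem 3.1 of the Simons workshop list [A+].
- Later randomized algorithms treat pencils [DDS] and forward errors for invariant subspaces and PCA [SML]. Others reach logarithmic precision, for Hermitian matrices [Sh] and for Schur forms in cubic time [C2].
- For Hermitian matrices, Sobczyk [So] gives deterministic algorithms in nearly matrix multiplication time. They compute a diagonalization in exact arithmetic and the eigenvalues in finite precision.
- For general matrices, Colbrook [C1] recently gave a deterministic shattering and diagonalization algorithm. It uses $O(n^3\operatorname{polylog}(n/\delta))$ exact real operations, each of unit cost regardless of the length of its operands. The eigenvector condition number divided by the gap is $O((n/\delta)^{20/3})$.

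To my knowledge, no subcubic deterministic shattering algorithm was known, even in exact arithmetic.

### New results

Inputs are written in binary, and only the leading $O_\varepsilon(\log(n/\delta))$ bits of each entry are read. Time is counted in bit operations on a random access machine.

**Theorem 1.** There is an absolute constant $c_0$ such that, for every $\varepsilon>0$, there are a constant $C_\varepsilon$ and a deterministic algorithm with the following property. Given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ and $0<\delta<1/2$, it outputs an invertible $V$ and a diagonal $D$, with entries of $O_\varepsilon(\log(n/\delta))$ bits, such that
$$\|A-VDV^{-1}\|\le\delta,\qquad \|V\|,\|V^{-1}\|\le(n/\delta)^{C_\varepsilon},\qquad \min_{i\ne j}|D_{ii}-D_{jj}|\ge(\delta/n)^{C_\varepsilon}.$$
It uses $O_\varepsilon(n^{\omega+\varepsilon}\log^{c_0}(n/\delta))$ bit operations.

**Corollary 2.** Within the same time bound one can deterministically compute each of the following.

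1. *Shattering.* A matrix $E$ with $\|E\|\le\delta$ such that the eigenvector condition number and inverse eigenvalue gap of $A+E$ are $(n/\delta)^{O_\varepsilon(1)}$.
2. *Schur form.* A matrix $Q$ and an upper triangular $T$ with $\|Q^*Q-I\|\le\delta$ and $\|A-QTQ^*\|\le\delta$. If $A$ is Hermitian, $T$ can be taken real and diagonal.
3. *Pencils.* Given also any $B$ with $\|B\|\le1$, matrices $V,W$ of condition number $(n/\delta)^{O_\varepsilon(1)}$ and a diagonal $D$ with $\|A-WDV^{-1}\|\le\delta$ and $\|B-WV^{-1}\|\le\delta$.

These are complexity results, and the algorithm is not practical. The exponent $C_\varepsilon$ is much larger than those in [BGKS, C1]. Intermediate numbers may have $n^{O(\varepsilon)}\operatorname{polylog}(n/\delta)$ bits, and their cost is included in the bound.

### Outline

We split a matrix into diagonal blocks that are smaller by a factor $b\approx n^{\Theta(\varepsilon)}$, at polynomial cost in conditioning. A constant number of such rounds diagonalizes it.

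Section 3 finds one perturbation that makes $A-z$ well conditioned at polynomially many prescribed points $z$. It uses far fewer matrix products than there are points, and it loses only a factor independent of the size of the perturbation. Section 4 passes from points to whole circles. This either splits the matrix or exhibits a point $z$ at which $A-z$ has many small singular values. Section 5 removes such points with a derandomized matrix Brownian motion, and shows that only a few essentially different ones can ever occur. Section 6 handles small blocks and finishes the proof.

## 2. Conventions and tools

### Parameters

Assume that $\delta$ is a power of two. Fix $\omega_0\in(\omega,\omega+\varepsilon/2)$. The exponent $\omega$ is the same over $\mathbb Q$ and $\mathbb C$, so $p\times p$ matrices of $\ell$-bit dyadic numbers can be multiplied exactly in $O(p^{\omega_0}(\ell+\log p)^2)$ bit operations.

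Fix an integer $a\ge100$, to be chosen in terms of $\varepsilon$. Let $b$ be the least power of $4$ such that $b\ge b_0$ and
$$N:=b^a\ge\max\{2n,\log(1/\delta)\}.$$
Put $\Xi=N/\delta$ and $L=\log\Xi\le2N$.

Until the final accounting in Section 6, constants in $O(\cdot)$ depend only on $a$ and $\omega_0$. The constant $b_0$ is chosen last. Since $\log N=a\log b$, we may therefore assume that each quantity of size $O(\log^{O(1)}N)$ below is at most $\sqrt b$.

A positive number is *moderate* if it lies between $\Xi^{-O(1)}$ and $\Xi^{O(1)}$. We write $\widetilde O(T)$ for $O(T(bL)^c)$, where **the exponent $c$ is absolute and does not depend on $a$**.

Throughout, $p\le n$, and $\nu$ is a power of two with $\max(2,p)\le\nu\le2p$. Thus $\nu\le N$. Matrices and points passed to subroutines have norm at most $\Xi^{O(1)}$.

Let $\#_\eta(M)$ be the number of singular values of $M$ that are at most $\eta$. By the min-max principle,
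$$\#_\eta(M+E)\le\#_{\eta+\|E\|}(M),\qquad |\#_\eta(M+E)-\#_\eta(M)|\le\operatorname{rank}E.$$
We also use the following fact, obtained by differentiating $(1+x)^{1/m}$.

**(R)** If $m\ge2$ and $|v^m-1|\le\rho\le1/2$, then $v$ is within $\rho$ of an $m$th root of unity.

### Precision

Consider a computation of depth $\widetilde O(1)$ made of matrix sums, products, adjoints, inverses and submatrices. Suppose all its matrices, including the inverses, have norm at most $2^{\widetilde O(1)}$. Each operation is $2^{\widetilde O(1)}$-Lipschitz in a neighbourhood of radius $2^{-\widetilde O(1)}$ of its exact arguments. Hence fixed-point numbers of $\widetilde O(1)$ bits give the result to any prescribed accuracy $2^{-\widetilde O(1)}$.

Each operation then costs $\widetilde O(p^{\omega_0})$. For inversion, take $K=2^{\widetilde O(1)}$ with $K\ge\|X\|^2$, put $Y=I-X^*X/K$, and truncate
$$X^{-1}=K^{-1}\Big(\prod_{j\ge0}(I+Y^{2^j})\Big)X^*$$
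after $\widetilde O(1)$ factors.

The matrices below are exact objects, determined by the input and by the algorithm's discrete choices. In particular, each perturbation is a sum of $\widetilde O(1)$ explicit matrices. To *compute* such an object means to approximate it as just described. Discrete choices are made by comparing real numbers evaluated to error $N^{-20}$, and every comparison has room for this error.

**Lemma 2.1 (sums of log-determinants).** Let $m\le N^{O(1)}$ be a power of two and let $K$ be moderate. Suppose that the $p\times p$ Hermitian matrix $B(\zeta)=B_0+\zeta B_1+\bar\zeta B_1^*$ has spectrum in $[1/K,K]$ whenever $\zeta^m=1$. Then $\sum_{\zeta^m=1}\log\det B(\zeta)$ can be computed in time $\widetilde O(p^{\omega_0})$.

*Proof.* For $m=1$, add the log-determinants of a half-size principal block and its Schur complement, computed recursively. Both have spectrum in $[1/K,K]$.

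For $m\ge2$ we use cyclic reduction [BGN]. With $C=\zeta B_1+\bar\zeta B_1^*$,
$$\det B(\zeta)\det B(-\zeta)=\det B_0\,\det(B_0-CB_0^{-1}C).$$
The two matrices on the right are the arithmetic and harmonic means of $B(\pm\zeta)$, so their spectra lie in $[1/K,K]$. The second equals $B_0'+\zeta^2B_1'+\bar\zeta^2B_1'^*$, where
$$B_0'=B_0-B_1B_0^{-1}B_1^*-B_1^*B_0^{-1}B_1,\qquad B_1'=-B_1B_0^{-1}B_1.$$
The sum is thus $(m/2)\log\det B_0$ plus a sum of the same form with $m/2$ terms. ∎

**Lemma 2.2 (spectral projectors).** If $\|(A-z)^{-1}\|\le\Xi^{O(1)}$ on a circle of moderate radius, the spectral projector of $A$ for its interior can be computed in time $\widetilde O(p^{\omega_0})$.

*Proof.* This is Newton's sign iteration; compare [BGKS]. Shift and scale so that the circle is the unit circle and $\|(I-\zeta A)^{-1}\|\le K$ on it, with $K$ moderate.

The matrices $F_m=(I-A^m)^{-1}$ and $(I+A^m)^{-1}$ are the averages of $(I-\zeta A)^{-1}$ over $\zeta^m=1$ and $\zeta^m=-1$. They have norm at most $K$. Moreover,
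$$F_{2m}=F_m^2(2F_m-I)^{-1},\qquad (2F_m-I)^{-1}=2(I+A^m)^{-1}-I.$$
The function $(I-\zeta A)^{-1}$ is holomorphic and bounded by $2K$ on an annulus of moderate width. Its constant Laurent coefficient is the projector, and $F_m$ is the sum of the coefficients with index divisible by $m$. By Cauchy's estimates, $\widetilde O(1)$ doublings suffice. ∎

A *Pauli matrix* of order $d=2^q$ is a tensor product of $q$ matrices from $\{I,\sigma_x,\sigma_y,\sigma_z\}$. It is Hermitian and unitary, with one nonzero entry per row. The next construction is due to Ambainis and Smith [AS].

**Lemma 2.3.** For $d=2^q\ge2$ and $0<\beta\le1/2$, one can list in time $\operatorname{poly}(q/\beta)$ a multiset $\mathcal G(d,\beta)$ of $O((q/\beta)^2)$ Pauli matrices such that, for uniform $g\in\mathcal G(d,\beta)$ and all $X,Y$,
$$\Big|\mathbb E\operatorname{Tr}(XgYg)-\tfrac1d\operatorname{Tr}X\operatorname{Tr}Y\Big|\le\beta\|X\|_F\|Y\|_F,\tag{1}$$
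$$\mathbb E|\operatorname{Tr}(gX)|^2\le(\beta+d^{-2})\,d\,\|X\|_F^2.\tag{2}$$

*Proof.* Index the Pauli matrices by $\mathbb F_2^{2q}$. By [AGHP], there is a multiset of the stated size and construction time on which every nontrivial character has mean at most $\beta$ in absolute value.

The Pauli matrices form an orthogonal basis, each of squared Frobenius norm $d$. For a Pauli matrix $h\ne I$ we have $ghg=\pm h$, and the sign is a nontrivial character of the index of $g$. This gives (1). By Fourier inversion, each Pauli matrix has probability at most $\beta+d^{-2}$. Parseval's identity gives (2). ∎

All expectations below are averages over short explicit lists, which the algorithm searches.

## 3. Invertibility at polynomially many points

A *sampled circle* is a set $\{c+r\zeta:\zeta^m=1\}$, with $m$ a power of two. A single point is allowed.

**Proposition 3.1.** Put $e=11(a+1)(18a+1)$.

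(a) Let $A$ be $p\times p$, let $\sigma$ be moderate, and let $Z$ consist of $J$ sampled circles with at most $N^8$ points in total. In time $\widetilde O(Jp^{\omega_0})$ one can find $E$ with $\|E\|\le\sigma$ and
$$\sigma_{\min}(A+E-z)\ge\sigma N^{-e}\qquad\text{for all }z\in Z.$$

(b) Given a $p\times p$ orthogonal projector $\Pi$ of rank $k\ge1$, one can find in time $\widetilde O(p^{\omega_0})$ a $p\times k$ matrix with the same range as $\Pi$ and singular values in $[N^{-e},1]$.

We prove both parts together. Let $H_1,H_2\subseteq\mathbb C^\nu$ be subspaces of equal dimension, and consider maps $M_z:H_1\to H_2$ for $z\in Z$. Adding a $\nu\times\nu$ matrix to $M_z$ means adding its compression to these subspaces. Operators on a subspace are extended by zero when needed.

In (a), $H_1=H_2=\mathbb C^p$ and $M_z=A-z$. In (b), $H_1=\mathbb C^k$, $H_2=\operatorname{range}\Pi$, $\sigma=1$, and there is just one map, $M=0$.

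**Lemma 3.2 (one phase).** Let $t=b^i$ with $i\ge0$ an integer, and put $\eta=\sigma/N^{11}$. Write $\bar k_z=\#_\sigma(M_z)$. Suppose we are given $F\in[1,N^9]$ with $\sum_z\bar k_z\le F$, and put
$$F_>=\sum_{z:\,\bar k_z>t}\bar k_z.$$
In time $\widetilde O(Jp^{\omega_0})$ one can find $E$ with $\|E\|\le\sigma/2$ such that the numbers $k_z=\#_\eta(M_z+E)$ satisfy $k_z\le\bar k_z$ and
$$\sum_{z:\,k_z>t/b}k_z=O(\log^2N)\,(F_>+F/b).\tag{3}$$

*Proof.* We greedily increase the potential
$$\Phi=\sum_z\log\det(M_z^*M_z+\eta^2I).$$
From now on $M_z$ denotes the current perturbed map and $k_z=\#_\eta(M_z)$. The numbers $\bar k_z$ stay fixed.

**Step 1: the iteration.** Put $d=\min(\nu,bt)$ and $\beta=b^{-4}$. Each iteration constructs two $d\times\nu$ matrices $S,S'$ of norm at most $\sqrt\nu$, as described in Step 2. It then tests the perturbations
$$\tau E_g,\qquad E_g=8b^2\eta\,S'^*gS,\qquad g\in\mathcal G(d,\beta),\quad\tau^{b^4}=1.$$
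If one of them has estimated gain in $\Phi$ at least $2F/b^4$, it is applied. Otherwise the phase stops. Thus an applied perturbation gains at least $F/b^4$, and at termination every candidate gains at most $3F/b^4$.

Consider total perturbations in the ball of radius $N^2\eta=\sigma/N^9$. An initial singular value at most $\sigma$ changes its term of $\Phi$ by $O(\log N)$. Each of the at most $N^9$ other terms changes by $O(N^{-9})$. So the oscillation of $\Phi$ on the ball is at most
$$U=O(F\log N).$$
Any $b^5+2$ steps stay inside the ball, because $\|E_g\|\le8b^2N\eta$. The phase therefore stops after at most $Ub^4/F<b^5$ steps. Throughout the phase,
$$k_z\le\#_{\sigma/2}(M_z)\le\bar k_z.\tag{4}$$

**Step 2: compressing the approximate kernels.** Put
$$P_z=\eta^2(M_z^*M_z+\eta^2I)^{-1},\qquad Q_z=\eta^2(M_zM_z^*+\eta^2I)^{-1}.$$
Each has exactly $k_z$ eigenvalues in $[1/2,1]$. For a $\nu\times\nu$ matrix $W\succeq0$, define
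$$\phi_z(W)=\log\det(I+P_z^{1/2}WP_z^{1/2}),\qquad
\Delta_z(W)=2\phi_z\big(\tfrac{I+W}2\big)-\phi_z(I)-\phi_z(W).$$
The function $\phi_z$ is concave, so $\Delta_z\ge0$. With $W$ compressed to $H_1$,
$$\phi_z(W)=\log\det(M_z^*M_z+\eta^2(I+W))-\log\det(M_z^*M_z+\eta^2I).$$
Thus Lemma 2.1 evaluates $\Phi$ and $\sum_z\Delta_z(W)$ in time $\widetilde O(Jp^{\omega_0})$. In case (b) we form the compressions using $\Pi$, so no basis of $H_2$ is needed.

Start with $S=I_\nu$ and repeatedly halve the number of rows until it is $d$. Suppose $S$ has $d'>d$ rows. For $g\in\mathcal G(d',\beta)$ with $g\ne I$, let $T_\pm$ be $(d'/2)\times d'$ matrices with $T_\pm^*T_\pm=I\pm g$. These are explicit, since $g$ is a traceless involution with one nonzero entry per row. Replace $S$ by the candidate $T_\pm S$ that minimizes the new value of $\sum_z\Delta_z(S^*S)$. At all times $\|S\|^2\le\nu$.

We bound the average increase. Fix $z$ and put
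$$W=S^*S,\quad W_\pm=S^*(I\pm g)S,\quad Y=SP_zS^*,\quad\widehat Y=Y(I+Y)^{-1}.$$
The matrix $Y+gYg$ is block diagonal in the eigenspaces of $g$, with blocks equivalent to $T_\pm YT_\pm^*$. Also
$$I+Y+gYg=(I+Y)(I-\widehat Yg\widehat Yg)(I+gYg).$$
Consequently
$$\phi_z(W_+)+\phi_z(W_-)=2\phi_z(W)+\log\det(I-\widehat Yg\widehat Yg).$$
The eigenvalues of $\widehat Yg\widehat Yg$ lie in $[0,\nu/(\nu+1)]$. Applying concavity to the first term of $\Delta_z$ gives
$$\frac{\Delta_z(W_+)+\Delta_z(W_-)}2-\Delta_z(W)\le\log(\nu+1)\operatorname{Tr}(\widehat Yg\widehat Yg).$$

Let $y=\operatorname{Tr}\widehat Y$. By (1), the mean of the last trace is at most $y^2/d'+\beta y$. Discarding $g=I$ cannot increase the mean, since $I$ maximizes the trace. Some $g\ne I$ remains, as $I$ has probability at most $\beta+1/4$.

By (4), all but $\bar k_z$ eigenvalues of $Y$ are at most $4\nu\eta^2/\sigma^2$. Hence $y\le\bar k_z+N^{-9}$. Also $y\le d'$ and $d'\ge bt$, so $y^2/d'\le y\min(1,y/(bt))$. The latter function of $y$ is increasing and $2$-Lipschitz. Therefore
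$$\sum_z(y^2/d'+\beta y)\le F_>+F/b+\beta F+3/N=O(F_>+F/b).$$
There are $O(\log N)$ halvings, and $\Delta_z(I)=0$.

Construct $S'$ in the same way from the maps $M_z^*$, that is, from $Q_z$. The final values $\Delta_z,\Delta_z'$ of the two constructions satisfy
$$\sum_z(\Delta_z+\Delta_z')=O(\log^2N)(F_>+F/b).\tag{5}$$

**Step 3: a useful direction exists.** Let $x_i$ be the generalized eigenvalues of $I+P_z^{1/2}S^*SP_z^{1/2}$ relative to $I+P_z$. Then
$$\Delta_z=\sum_i\log\frac{(1+x_i)^2}{4x_i}.$$
Each $x_i<5/6$ contributes at least $1/121$. On a subspace of dimension $k_z$, the form $I+P_z$ is at least $3/2$. By min-max, $SP_zS^*$ thus has at least
$$m_z=\max\{0,\ k_z-\lfloor121(\Delta_z+\Delta_z')\rfloor\}$$
eigenvalues that are at least $1/4$. The same holds for $S'Q_zS'^*$. Let $R,R'$ be orthogonal projectors onto $m_z$ such eigenvectors of the two matrices.

Write $s_i(\cdot)$ for singular values, and define
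$$C_z=\eta^{-1}Q_z^{1/2}E_gP_z^{1/2},\qquad\Gamma_z(g)=\sum_i\log^+\!\big(s_i(C_z)^2\big)\ge0.$$
The nonzero singular values of $C_z$ are those of $8b^2(S'Q_zS'^*)^{1/2}g(SP_zS^*)^{1/2}$. They dominate those of $2b^2R'gR$. For $0\le s\le1$ we have $\log^+(4b^4s^2)\ge s^2-\beta$. By (1),
$$\mathbb E\,\Gamma_z(g)\ge\mathbb E\operatorname{Tr}(RgR'g)-\beta m_z\ge m_z^2/d-2\beta m_z.$$
If $k_z>t/b$ and $m_z\ge k_z/2$, this is at least $k_z/(8b^2)$. If $m_z<k_z/2$, then $k_z\le242(\Delta_z+\Delta_z')$.

Suppose that, at termination,
$$\sum_{z:\,k_z>t/b}k_z>242\sum_z(\Delta_z+\Delta_z')+F/b.\tag{6}$$
Then some $g$ satisfies $\Gamma:=\sum_z\Gamma_z(g)\ge F/(8b^3)$. We show that this is impossible.

**Step 4: the direction increases the potential.** Let $u_z(\tau)$ be the change in the $z$th term of $\Phi$ on adding $\tau E_g$, and let $u=\sum_zu_z$. Put $M=M_z$, $G=M^*M+\eta^2I$ and $G'=MM^*+\eta^2I$. The first factor in
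$$\begin{pmatrix}G^{-1/2}M^*&\eta G^{-1/2}\\ \eta G'^{-1/2}&-G'^{-1/2}M\end{pmatrix}
\begin{pmatrix}M+\tau E_g\\ \eta I\end{pmatrix}G^{-1/2}
=\begin{pmatrix}I+\tau X\\ \tau C_z\end{pmatrix}$$
is unitary, and $X$ does not depend on $\tau$. The Gram determinant of the right side is $\exp u_z(\tau)$.

Choose orthonormal bases of $H_1,H_2$ in which $C_z$ is diagonal. Form a maximal minor by taking row $i$ from the bottom block when $s_i(C_z)>1$, and from the top block otherwise. The minor is a power of $\tau$ times a polynomial whose squared modulus at zero is $\exp\Gamma_z(g)$. Apply Cauchy–Binet and multiply over $z$. We obtain a polynomial $f$ and an integer $0\le\ell\le N^9$ with
$$\log|f(0)|^2=\Gamma,\qquad\log|\tau^\ell f(\tau)|^2\le u(\tau).$$

The function $s\mapsto\log(s^2+\eta^2)$ is $1/\eta$-Lipschitz, so $u$ is $N^{11}$-Lipschitz. Put $\rho=N^{-12}$. By (R) and the stopping rule,
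$$\log|f(\tau)|^2\le4F/b^4\qquad\text{when }|\tau^{b^4}-1|=\rho.$$
On $|\tau|=2$ we have $\log|f|^2\le U$.

Consider the region $\{|\tau|<2,\ |\tau^{b^4}-1|>\rho\}$, which contains zero. The function $\log(|\tau^{b^4}-1|/\rho)$ is harmonic and nonnegative there, and it is at least $b^4/2$ on the outer circle. The maximum principle for the subharmonic function $\log|f|^2$ gives
$$\Gamma\le\frac{4F+2U\log(1/\rho)}{b^4}=O\Big(\frac{F\log^2N}{b^4}\Big)<\frac F{8b^3}.$$
So (6) is false, and (5) gives (3). ∎

*Proof of Proposition 3.1.* Run $a+1$ phases with $t=b^a,b^{a-1},\dots,1$, keeping $F$ fixed. Each phase uses the previous $\eta$ as its $\sigma$. In the first phase $F_>=0$, since $b^a\ge\nu$. The left side of (3) is the value of $F_>$ for the next phase, and after the last phase it is the total count. That count is therefore at most
$$O(\log^{2a+2}N)\,F/b\le F/\sqrt b.$$
Start from $F=N^9$ and repeat this $18a+1$ times, dividing $F$ by $\sqrt b$ each time. The total count is then less than one, hence zero, at threshold $\sigma N^{-e}$. The norms of the perturbations sum to at most $\sigma$. ∎

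## 4. Splitting, or finding a large approximate eigenspace

A resolvent can be huge between sample points. The following Bernstein-type estimate (compare [BE]) rules this out when the circle lies in an annulus without eigenvalues.

**Lemma 4.1.** Let $0<w\le1$. Suppose no eigenvalue $\lambda$ of the $p\times p$ matrix $A$ satisfies $|\log(|\lambda-c|/r)|<w$. If $\|(A-z)^{-1}\|\le K$ at $m\ge256p/w$ equally spaced points of $|z-c|=r$, then $\|(A-z)^{-1}\|\le2K$ on the whole circle.

*Proof.* Normalize to the unit circle. Let $R(z)=(A-z)^{-1}$, and let $K'$ be its maximum norm on the circle.

Each function $\beta_i(z)=(z-\lambda_i)/(1-\bar\lambda_iz)$ has modulus one on the circle. Its zero and pole are at distance at least $w/2$ from the circle. So $|\beta_i'/\beta_i|\le8/w$ within distance $w/4$, and $\log|\beta_i|\ge-1/(2p)$ within distance $w/(16p)$.

The function $R\prod_{|\lambda_i|<1}\beta_i$ is holomorphic inside the circle. The function $R\prod_{|\lambda_i|>1}\beta_i$ is holomorphic outside, including at infinity. Both are bounded by $K'$ on these domains. Hence $\|R\|\le2K'$ within distance $w/(16p)$ of the circle, and Cauchy's estimate gives $\|R'\|\le32pK'/w$ on the circle. Thus
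$$K'\le K+32\pi pK'/(wm)\le K+K'/2.\qquad∎$$

**Proposition 4.2.** Put $e'=a(e+6)$. Given $A$, moderate numbers $r,\sigma$, and $J\le N$ centres, one can find in time $\widetilde O(Jp^{\omega_0})$ a matrix $E$ with $\|E\|\le\sigma$ and, for each centre $c$, a radius $r_c\in[r,2r]$ such that
$$\sigma_{\min}(A+E-z)\ge\sigma N^{-e'}\qquad\text{whenever }|z-c|=r_c.$$

*Proof.* Put $m=N^6$. For each centre we keep an interval $\mathcal I$, initially $[0,1/2]$, whose points $x$ represent radii $r\exp(x)$. There are $a$ stages, with perturbation budgets $\sigma_1=\sigma/2$ and $\sigma_{s+1}=\sigma_sN^{-e}/m$.

At stage $s$, divide each interval into $8b$ parts of length $h$, with endpoints $x_0,\dots,x_{8b}$. Sample each corresponding circle at $m$ points. Apply Proposition 3.1 to all these circles, for all centres at once, obtaining a matrix $A_s$. For each centre, use Lemma 2.1 to compute the mean $\psi_j$ of $\log|\det(A_s-z)|$ over its $j$th sampled circle. Choose $1\le j<8b$ minimizing $\psi_{j+1}-2\psi_j+\psi_{j-1}$, and replace $\mathcal I$ by $[x_j-h/2,x_j+h/2]$. At every stage, $h\ge\frac12(8b)^{-a}\ge2N^{-2}$.

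We analyse all these choices using the eigenvalues $\lambda_i$ of the *final* matrix $A_a$. Fix a centre and put $y_i=\log(|\lambda_i-c|/r)$. We claim that at each stage
$$\Big|\psi_j-\sum_i\big(\log r+\max(x_j,y_i)\big)\Big|\le N^{-3}.\tag{7}$$

First, $\|A_a-A_s\|\le2\sigma_sN^{-e}/m$. Replacing $A_s$ by $A_a$ therefore changes $\psi_j$ by at most $4p/m$. It also follows that every $\lambda_i$ is at distance at least $\sigma_sN^{-e}/2$ from every sample point.

Second, the sample mean of $\log|\lambda_i-z|$ is
$$\log r+\max(x_j,y_i)+m^{-1}\log|1-v^m|,$$
where $v$ is $(\lambda_i-c)/(r\exp x_j)$ or its reciprocal, chosen so that $|v|\le1$. The distance from $v$ to the $m$th roots of unity is at least $\Xi^{-O(1)}$. By (R), $|\log|1-v^m||=O(L)$. The total error is $O(pL/m)\le N^{-3}$, which proves (7).

Dividing the computed second difference by $h$ thus gives, to within $1/20$, the number
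$$W_j=\sum_i(1-|y_i-x_j|/h)_+.$$
If the old interval contains $k$ of the $y_i$, then $\sum_jW_j\le k$. The new interval contains at most
$$2W_j\le2\Big(\frac k{8b-1}+\frac1{10}\Big)\le\frac k{3b}+\frac15$$
of them. After $a$ stages this bound is below one, so the interval contains none. Its midpoint represents a circle sampled in the last stage. Lemma 4.1 with $w=N^{-2}$ finishes the proof. ∎

From now on put $\theta=b^{-2}$.

**Proposition 4.3.** Let $\|A\|\le3$, and let $\eta\le1/\Xi$ be moderate. In time $\widetilde O(p^{\omega_0})$ one can produce one of the following:

1. matrices $A',V$ with $\|A'-A\|\le\eta$ and $\|V\|,\|V^{-1}\|\le\Xi^{O(1)}$, such that $V^{-1}A'V$ is block diagonal with blocks of order at most $p/b$;
2. a point $c$ with $|c|\le5$ and $\#_{3\eta}(A-c)>11\theta p$.

*Proof.* Call a disc *heavy* if it contains more than $p/b$ eigenvalues, and *light* otherwise. Level zero consists of the heavy disc $|z|<4$.

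At level $j\ge1$, put $r_j=4b^{-j}$. Take as centres the points of $r_j\mathbb Z[i]$ within distance $r_j$ of a heavy disc of level $j-1$. Apply Proposition 4.2 to the current matrix with radius $r_j$ and budget $\sigma_j$, where
$$\sigma_1=\eta/2,\qquad\sigma_{j+1}=\sigma_jN^{-e'}/4.$$
The resulting open discs cover the heavy discs of level $j-1$. Count their eigenvalues by taking traces in Lemma 2.2. All later perturbations together have norm at most $\sigma_jN^{-e'}/2$. They preserve these counts, and they preserve the resolvent bounds up to a factor two.

A point lies in at most $25$ discs of one level. Each level therefore has at most $25b$ heavy discs and $O(b^3)$ centres.

Stop when no disc of the current level is heavy, or when $r_j\le\eta^2/4$. Let $A'$ be the final matrix. There are $O(L/\log b)$ levels, and each loses a factor $4N^{e'}=b^{O(1)}$. So the resolvent of $A'$ is bounded on all the circles by some $K=\Xi^{O(1)}$, with $K\ge\Xi$.

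*Suppose no heavy disc remains.* The light discs $\mathcal D_1,\dots,\mathcal D_m$ of all levels cover the spectrum of $A'$, and $m=\widetilde O(1)$. Let $\Pi_i$ be the spectral projector of $A'$ for $\mathcal D_i$, and put
$$P_i=\Pi_i\prod_{j<i}(I-\Pi_j).$$
These are spectral projectors of rank at most $p/b$ that sum to $I$. Each is a Cauchy integral over arcs of our circles, so $\|P_i\|=O(mK)$.

For any projector $P$, the orthogonal projector onto its range is $P(P+P^*-I)^{-1}$, and $(P+P^*-I)^2\succeq I$. Both facts follow by writing $P=\left(\begin{smallmatrix}I&X\\0&0\end{smallmatrix}\right)$ in an orthonormal basis. Proposition 3.1(b) therefore gives a basis $U_i$ for the range of each nonzero $P_i$, with singular values in $[N^{-e},1]$. The matrix $V=[U_1\ U_2\ \cdots]$ block diagonalizes $A'$. Its inverse has block rows $(U_i^*U_i)^{-1}U_i^*P_i$. This gives outcome 1.

*Suppose a heavy disc remains.* Let $c$ be its centre and $z_0$ a boundary point. There are $k>p/b$ eigenvalues of $A'$ within $\eta^2$ of $z_0$. By Weyl's product inequality, the product of the $k$ smallest singular values of $A'-z_0$ is at most $\eta^{2k}$.

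That product is also at least $K^{-\ell}\eta^k$, where $\ell=\#_\eta(A'-z_0)$. Hence
$$\ell\ge\frac{k\log(1/\eta)}{\log K}=\Omega(p/b),$$
which exceeds $11\theta p$ for large $b$. Finally, $\#_{3\eta}(A-c)\ge\ell$. This gives outcome 2. ∎

## 5. Removing large approximate eigenspaces

We first treat a given list of points. The threshold $\theta$ in the next lemma does not depend on the length of the list; this is what will let us pass to all points. The proof discretizes the method of characteristics for free Brownian motion (see [Bi, vSW]) and derandomizes it with Lemma 2.3.

**Lemma 5.1.** Let $1\le J\le N^3$ and $p\ge2J\theta^{-13}$. Given at most $J$ matrices $M_j$ of order $p$, one can find $E$ with
$$\|E\|_F^2\le2p,\qquad\#_\theta(M_j+E)\le8\theta p\quad\text{for all }j.$$
The time is $\widetilde O(J^cp^{\omega_0})$, with $c$ absolute.

*Proof.* Let $s$ be the largest power of two with $s\le\theta^{13}/J$. Then $\nu^{-2}\le s$. For a matrix $M$ and $\eta>0$, put
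$$R=\begin{pmatrix}-i\eta I&M\\M^*&-i\eta I\end{pmatrix}^{-1},\qquad
v=\frac1{2\nu}\operatorname{Im}\operatorname{Tr}R=\frac\eta\nu\operatorname{Tr}(M^*M+\eta^2I)^{-1}.$$
Write $v'=\partial v/\partial\eta$. Then $\|R\|\le1/\eta$, $v\le1/\eta$ and $|v'|\le v/\eta$. Both diagonal blocks of $R$ have trace $i\nu v$. Since $\partial_\eta R=iR^2$, both diagonal blocks of $R^2$ have trace $\nu v'$.

Start with $E=0$ and $\eta=1+\theta$, and take $s^{-2}$ steps of the form
$$E\leftarrow E+s\tau\hat g,\qquad\eta\leftarrow\eta-s^2.$$
Here $\tau\in\{\pm1,\pm i\}$, and $\hat g$ is the leading $p\times p$ block of some $g\in\mathcal G(\nu,s)$. Throughout, $\theta\le\eta\le2$.

Fix $M=M_j+E$, and put $G=\left(\begin{smallmatrix}0&\tau\hat g\\ \bar\tau\hat g&0\end{smallmatrix}\right)$. By the resolvent expansion, one step changes $v$ by
$$\xi=-\frac s{2\nu}\operatorname{Im}\operatorname{Tr}(GR^2)-s^2v'+\frac{s^2}{2\nu}\operatorname{Im}\operatorname{Tr}(R^2GRG)+O(s^3\theta^{-4}).$$
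Averaging over $\tau$ removes the first term and turns $\operatorname{Tr}(R^2GRG)$ into
$$\operatorname{Tr}\big((R^2)_{11}\hat gR_{22}\hat g\big)+\operatorname{Tr}\big((R^2)_{22}\hat gR_{11}\hat g\big).$$
Pad the blocks with zeros and apply (1). The mean of this expression is $2i\nu vv'+O(s\nu\theta^{-3})$. Applying (2) to the linear term of $\xi$, we obtain
$$\mathbb E\xi=s^2(v-1)v'+O(s^3\theta^{-4}),\qquad\mathbb E\xi^2=O(s^3\theta^{-8}).$$

Put $x_j=(v-1)_+$, and suppose $x_j\le1$. Then $|v'|\le2/\eta$. The new value of $x_j^2$ is at most $(x_j+\xi)^2$, so its mean is at most
$$x_j^2(1+4s^2/\eta)+O(s^3\theta^{-8}).$$

Define
$$\Psi=(\eta/\theta)^4\sum_jx_j^2+\frac{\|E\|_F^2}{2p}.$$
Initially $\Psi=0$. While $\Psi\le1$, every $x_j$ is at most one. We have $(\eta-s^2)^4(1+4s^2/\eta)\le\eta^4$, and the mean increase of $\|E\|_F^2$ is at most $s^2p$. So the mean increase of $\Psi$ is at most
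$$s^2/2+O(Js^3\theta^{-12})\le3s^2/4.$$
By testing all pairs $(\tau,g)$, we find a step that increases $\Psi$ by at most $s^2$. Thus $\Psi\le1$ throughout.

At the end, $\eta=\theta$, $\|E\|_F^2\le2p$, and $v\le2$ for every $j$. Each singular value at most $\theta$ contributes at least $1/(2\theta\nu)$ to $v$. There are therefore at most $4\theta\nu\le8\theta p$ of them. ∎

Fix a $p\times p$ matrix $B$. Let $\Pi_z$ be the orthogonal projector onto the graph $\{(x,(B-z)x)\}\subset\mathbb C^{2p}$, and define the metric
$$\operatorname{dist}_B(z,w)=\|(I-\Pi_z)\Pi_w\|_F=\|\Pi_z-\Pi_w\|_F/\sqrt2.$$
The next two lemmas show that close points behave alike under every admissible perturbation, and that few points can be mutually far apart.

**Lemma 5.2.** Put $\gamma=\theta^5/256$. If $\operatorname{dist}_B(z,w)^2\le\gamma p$ and $\|E\|_F^2\le2p$, then
$$\#_{\theta/4}(B+E-w)\le\#_\theta(B+E-z)+3\theta p.$$

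*Proof.* Write $E=E_0+E_1$ with $\|E_0\|\le\sqrt{2/\theta}$ and $\operatorname{rank}E_1\le\theta p$. Replacing $E$ by $E_0$ changes each count by at most $\theta p$. The map $\mathcal L(x,y)=y+E_0x$ has norm at most $2\theta^{-1/2}$.

The graph of $B-w$ contains a subspace of dimension $\#_{\theta/4}(B+E_0-w)$ whose vectors $\xi=(x,y)$ satisfy $\|\mathcal L\xi\|\le\theta\|x\|/4$. These vectors also satisfy $\|\xi\|\le2\theta^{-1/2}\|x\|$.

At most $\theta p$ singular values of $(I-\Pi_z)\Pi_w$ exceed $\theta^2/16$. So on a further subspace of codimension at most $\theta p$, the vector $\xi'=\Pi_z\xi=(x',y')$ satisfies $\|\xi'-\xi\|\le\theta^{3/2}\|x\|/8$. Hence $\|x'\|\ge\|x\|/2$ and
$$\|(B+E_0-z)x'\|=\|\mathcal L\xi'\|\le\theta\|x\|/2\le\theta\|x'\|.$$
The map $\xi\mapsto x'$ is linear and injective on this subspace. Min-max completes the proof. ∎

**Lemma 5.3 (packing).** Let $\Lambda\ge\max(1,\|B\|)$ and $0<\gamma<1$. A set of points in $|z|\le\Lambda$ with pairwise $\operatorname{dist}_B^2>\gamma p$ has size $O(\gamma^{-1}\log^2(2\Lambda/\gamma))$.

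*Proof.* Put $u(z)=\log\det(M^*M+I)$, where $M=B-z$. Differentiation gives
$$\partial\bar\partial u=\operatorname{Tr}\big((M^*M+I)^{-1}(MM^*+I)^{-1}\big)\in[0,p].$$
Let $\mu$ be the measure with density $\partial\bar\partial u/\pi$. Its total mass is $p$, since $u(z)=2p\log|z|+o(1)$ at infinity. Write $\mathcal D(z,r)$ for a disc. By Jensen's formula, the mean of $u-u(z)$ on its boundary is
$$\mathcal N(z,r)=2\int_0^r\mu(\mathcal D(z,s))\,\frac{ds}s\le pr^2.$$

Let $\alpha_i$ be the principal angles between the graphs at $z$ and $w$. Then
$$\operatorname{dist}_B(z,w)^2=\sum_i\sin^2\alpha_i\le-\log\prod_i\cos^2\alpha_i
=u(z)+u(w)-\log\big|\det((B-z)^*(B-w)+I)\big|^2.$$
(The right side is Calabi's diastasis [Ca].) The determinant is a polynomial in $w$ that equals $\exp u(z)$ at $w=z$. By subharmonicity, the mean of $\operatorname{dist}_B(z,\cdot)^2$ on $|w-z|=r$ is at most $\mathcal N(z,r)$.

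For each point $z$ of the set, let $r(z)$ be the least power of two with $\mathcal N(z,r(z))>\gamma p/16$. Then $\sqrt\gamma/4\le r(z)\le16\Lambda$. The upper bound holds because $u(z)\le p\log(5\Lambda^2)$, while $u\ge p\log(36\Lambda^2)$ on $|w-z|=8\Lambda$. Splitting the integral for $\mathcal N$ at $\sqrt{\gamma/32}$ gives
$$\mu(\mathcal D(z,r(z)))=\Omega\big(\gamma p/\log(2\Lambda/\gamma)\big).\tag{8}$$

Suppose two points $z,w$ of the set have the same radius $r$ and $|z-w|\le r/4$. By minimality of $r$, the mean of $\operatorname{dist}_B(z,\cdot)^2$ over $\mathcal D(z,r/2)$ is at most $\gamma p/16$, and likewise for $w$. Both discs contain $\mathcal D(z,r/4)$, on which each mean is therefore at most $\gamma p/4$. The triangle inequality gives $\operatorname{dist}_B(z,w)^2\le\gamma p$, a contradiction.

Points with the same radius $r$ are thus $r/4$-separated, and their discs $\mathcal D(z,r)$ cover any point at most $81$ times. By (8), there are $O(\gamma^{-1}\log(2\Lambda/\gamma))$ such points. There are $O(\log(2\Lambda/\gamma))$ possible radii. ∎

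## 6. Completing the proof

For small blocks, any polynomial running time suffices. We use ascent on the discriminant, the idea behind Colbrook's algorithm [C1], in a slow form whose bit complexity is easy to bound.

**Lemma 6.1.** Let $A$ have order $p$, dyadic entries of $O(L)$ bits, and $\|A\|\le2$. Let $\delta'\le1$ be moderate. In $O((pL)^c)$ bit operations, with $c$ absolute, one can find $A'$ with $\|A'-A\|\le\delta'$ and an eigenvector matrix $V$ of $A'$ with $\|V\|\le\sqrt p$ and $\|V^{-1}\|\le64p^7/\delta'$. Computing $V$ to $\ell$ bits takes time polynomial in $p,L,\ell$.

*Proof.* Assume $p\ge2$. Choose powers of two $h\in[\delta'/(2p),\delta'/p]$ and $m\in[p^4,2p^4]$. Restrict the entries of $E$ to the grid $\{jh/m:j\in\mathbb Z,\ |j|\le m\}$, so that $\|E\|\le\delta'$. The discriminant $\operatorname{disc}(A+E)=\prod_{i<j}(\lambda_i-\lambda_j)^2$ is an integer polynomial of degree less than $p^2$ in the entries. It can be evaluated exactly in polynomial time.

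One of the choices $E=(jh/m)\operatorname{diag}(1,\dots,p)$ with $0\le j\le p^2$ has nonzero discriminant, since the discriminant is a nonzero polynomial in $j$. Start there. While changing one entry to another grid value at least doubles the modulus of the discriminant, make that change. Nonzero values have modulus between $2^{-O(p^2L)}$ and $6^{p^2}$, so there are $O(p^2L)$ changes. Let $A'=A+E$ be the result.

Let $f(t)$ be the discriminant as a function of one entry of $E$, with final value $t_0$. Put $M=\max_{[-h,h]}|f|$. Markov's inequality [BE], iterated, gives $|f^{(j)}|\le(p^4/h)^jM$ on $[-h,h]$. The maximum on the grid is therefore at least $M/2$, so $|f(t_0)|\ge M/4$. By Taylor's formula,
$$|f(t_0+\zeta)-f(t_0)|\le(\exp(1/8)-1)M<M/4\qquad\text{for complex }|\zeta|\le h/(8p^4).$$
On this disc the eigenvalues stay simple, so they are holomorphic in $\zeta$. They are bounded by $4$, so their derivatives at zero are at most $32p^4/h$ in modulus.

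As the chosen entry varies, these derivatives are the entries of the spectral projectors $P_i$ of $A'$. Hence $\|P_i\|\le64p^6/\delta'$. If $V$ has unit eigenvectors as columns, the rows of $V^{-1}$ have norms $\|P_i\|$. This proves the bounds.

The lower bound on the discriminant shows that all gaps are at least $2^{-O(p^2L)}$. Roots of a polynomial can be approximated deterministically in time polynomial in its degree, its coefficient length and the number of requested bits [P]. We can therefore compute $P_i=\prod_{j\ne i}(A'-\lambda_j)/(\lambda_i-\lambda_j)$ and normalize a column of norm at least $1/(2\sqrt p)$. ∎

**Proposition 6.2 (one round).** Under the hypotheses of Lemma 6.1, one can find in time $\widetilde O(p^{\omega_0})$ matrices $A',V$ with $\|A'-A\|\le\delta'$ and $\|V\|,\|V^{-1}\|\le\Xi^{O(1)}$, such that $V^{-1}A'V$ is block diagonal with blocks of order at most $\max(1,p/b)$.

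*Proof.* Put
$$h=\delta'/\Xi,\qquad B=A/h,\qquad\Lambda=5/h,\qquad\gamma=\theta^5/256.$$
Let $J=O(b^{10}L^2)\le N^3$ be the bound in Lemma 5.3. If $p<2J\theta^{-13}$, then $p=\widetilde O(1)$ and Lemma 6.1 suffices.

Otherwise start with an empty list $Z$ and repeat the following steps.

1. Apply Lemma 5.1 to the matrices $B-z$ for $z\in Z$, obtaining $E$. Any previous $E$ is discarded.
2. Apply Proposition 4.3 to $A+hE$ with $\eta=h\theta/12$.
3. In outcome 1, stop. In outcome 2, add $w=c/h$ to $Z$.

In outcome 1, the total perturbation is at most $h\sqrt{2p}+\eta\le\delta'$, as required.

In outcome 2, $|w|\le\Lambda$ and $\#_{\theta/4}(B+E-w)>11\theta p$. Every earlier $z\in Z$ has $\#_\theta(B+E-z)\le8\theta p$. Lemma 5.2 forces $\operatorname{dist}_B(z,w)^2>\gamma p$ for all these $z$. This metric depends only on $B$, so it is the same in every repetition. By Lemma 5.3, the list never has more than $J$ points. The procedure therefore stops within $J+1=\widetilde O(1)$ repetitions. ∎

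**Proof of Theorem 1.** Put $\delta_0=\delta/(a+3)$. For $j=0,\dots,a$ we construct a matrix $V_j$, a moderate power of two $K_j$, and a block diagonal matrix $B_j$ with entries of $O(L)$ bits, such that
$$\|V_j\|,\|V_j^{-1}\|\le K_j,\qquad\|A-V_jB_jV_j^{-1}\|\le(j+1)\delta_0.$$
The blocks of $B_j$ will have order at most $\max(1,n/b^j)$.

Take $V_0=I$, and let $B_0$ be a rounding of $A$. Given stage $j$, note that $\|B_j\|\le2K_j^2$. Apply Proposition 6.2 to each block of $B_j/K_j^2$, with $\delta'=\delta_0/(2K_j^4)$. Let $W$ be the direct sum of the resulting similarities, and put $V_{j+1}=V_jW$. Rescale the new blocks and round them to get $B_{j+1}$. The perturbation adds at most $\delta_0/2$ to the error. Since $V_{j+1}$ and its inverse have moderate norm, rounding to $O(L)$ bits adds at most $\delta_0/2$ more.

There are only $a$ rounds, so every exponent in $\Xi^{O(1)}$ is bounded in terms of $a$. None of these exponents depends on $b_0$, which we can now fix.

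The matrix $B_a$ is diagonal. Let $h$ be the largest power of two with $h\le\delta_0/(2K_a^2)$. Round the diagonal entries to $h\mathbb Z[i]$, and add $jh/N$ to the $j$th entry. The resulting matrix $D$ has gaps at least $h/N$, and the error grows by at most $\delta_0$. Rounding $V_a$ to $O(L)$ bits gives $V$, at a further cost of at most $\delta_0$.

For the final accounting, let constants depend on $\varepsilon$, and hence on $b_0$. We have $N=O_\varepsilon(n+\log(1/\delta))$, so every moderate number is polynomially bounded in $n/\delta$, as is its reciprocal. Block orders sum to $n$ in each round. The total time is therefore $O_\varepsilon(n^{\omega_0}(bL)^c)$, with $c$ absolute. Since $b=N^{1/a}$, choosing $a\ge\max(100,c,2c/\varepsilon)$ gives the theorem. ∎

**Proof of Corollary 2.** In each part, apply Theorem 1 with a polynomially smaller tolerance $\delta_1$, and round the final answer.

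1. Let $\widetilde A=VDV^{-1}$ have gap $g$, and put $\kappa=\|V\|\|V^{-1}\|$. On the circles of radius $g/3$ about its eigenvalues, the resolvent has norm at most $3\kappa/g$. Any matrix within $g/(6\kappa)$ of $\widetilde A$ therefore has exactly one eigenvalue inside each circle, with spectral projector of norm at most $2\kappa$. Its gap is at least $g/3$, and its eigenvector condition number is at most $2n\kappa$. Take $E$ to be a sufficiently accurate rounding of $\widetilde A-A$.

2. Compute the Cholesky factorization $V^*V=R^*R$ by block recursion on Schur complements, as in [SML]. The recursion has logarithmic depth and moderate norms and inverses, so the precision argument of Section 2 applies. The matrix $Q=VR^{-1}$ is unitary, $T=RDR^{-1}$ is upper triangular, and $QTQ^*=\widetilde A$. If $A$ is Hermitian, then $\|T-T^*\|_F\le2\sqrt n\,\delta_1$. Replacing $T$ by the real part of its diagonal changes it by at most this amount.

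3. Proposition 3.1(a) with $Z=\{0\}$ gives $B'$ with $\|B'-B\|\le\delta/2$ and $\|B'^{-1}\|\le(n/\delta)^{O_\varepsilon(1)}$. After rescaling, Theorem 1 gives $\|B'^{-1}A-VDV^{-1}\|\le\delta/4$. Put $W=B'V$. ∎

## References

- **[A+]** N. Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394, 2026.
- **[AGHP]** N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms* 3, 1992.
- **[AS]** A. Ambainis, A. Smith. Small pseudo-random families of matrices: derandomizing approximate quantum encryption. RANDOM 2004.
- **[BE]** P. Borwein, T. Erdélyi. *Polynomials and Polynomial Inequalities.* Springer, 1995.
- **[BGKS]** J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.* 23, 1959–2047, 2023.
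- **[BGN]** B. Buzbee, G. Golub, C. Nielson. On direct methods for solving Poisson's equations. *SIAM J. Numer. Anal.* 7, 1970.
- **[Bi]** P. Biane. On the free convolution with a semi-circular distribution. *Indiana Univ. Math. J.* 46, 1997.
- **[C1]** M. J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem. arXiv:2611.28614, 2026.
- **[C2]** M. J. Colbrook. Schur decomposition with logarithmic precision in cubic time up to logarithmic factors. arXiv:2611.29923, 2026.
- **[Ca]** E. Calabi. Isometric imbedding of complex manifolds. *Ann. of Math.* 58, 1953.
- **[DDS]** J. Demmel, I. Dumitriu, R. Schneider. Generalized pseudospectral shattering and inverse-free matrix pencil diagonalization. arXiv:2306.03700.
- **[P]** V. Y. Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. *J. Symbolic Comput.* 33, 2002.
- **[Sh]** R. Shah. Hermitian diagonalization in linear precision. SODA 2025.
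- **[SML]** A. Sobczyk, M. Mladenović, M. Luisier. Invariant subspaces and PCA in nearly matrix multiplication time. NeurIPS 2024.
- **[So]** A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. arXiv:2410.21550.
- **[vSW]** P. von Soosten, S. Warzel. Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24, 2019.
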